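\documentclass{amsart}
\usepackage{amsthm,amssymb,enumitem}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\rb}{\overline{\rho}}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]

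\begin{document}

\title[A local criterion for asymptotic Fermat]{A local criterion in every degree\\
for the asymptotic Fermat's Last Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of any degree. We prove the asymptotic
Fermat's Last Theorem over $F$ provided some prime above $2$ has residue
degree $1$, and some prime above $3$ has ramification index divisible by
neither $4$ nor $9$. The proof avoids $S$-unit equations. It uses a Frey
motive of rank $3$ whose level is prime to $2$.
\end{abstract}

\maketitle

\section{Introduction}
We say that the \textbf{asymptotic Fermat's Last Theorem} (asymptotic FLT)
holds over a number field $F$ if, for every sufficiently large prime $p$,
the equation
\begin{equation}\label{eqn:Fermat}
x^p+y^p+z^p=0, \qquad x,\,y,\,z \in F^\times
\end{equation}
has no solutions. For totally real $F$, Freitas and Siksek
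\cite[Theorem 3]{FS} derive this from a bound on the valuations of the
solutions to $\lambda+\mu=1$ in $\OO_F[1/2]^\times$. Freitas, Kraus and
Siksek \cite{FKS} found local conditions which force that bound. Their
Theorem 3 reads as follows.

\begin{thm}[Freitas, Kraus and Siksek]
Asymptotic FLT holds over every totally real field of odd degree in which
$2$ is totally ramified and $3$ splits completely.
\end{thm}

Their other two criteria also require odd degree and a single prime above
$2$. Sahoo \cite{Sahoo} has since extended the $S$-unit criterion, which
remains a hypothesis. Freitas and Kraus \cite[Theorem 1.2]{FK} have proved
asymptotic FLT over $\Q(\sqrt d)$ for squarefree $d>5$ with
$d\equiv 5 \pmod 8$ and $3\nmid d$, and they obtain it for a set of real
quadratic fields of density one. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $F$ be a totally real field. Suppose
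\begin{enumerate}[label=(\alph*)]
\item some prime of $F$ above $2$ has residue degree $1$;
\item some prime of $F$ above $3$ has ramification index divisible by
neither $4$ nor $9$.
\end{enumerate}
Then asymptotic FLT holds over $F$.
\end{theorem}

Nothing is assumed about the degree, or about the other primes above $2$ and
$3$. The theorem applies to fields where the criterion of \cite{FS} fails.
One is $\Q(\sqrt{129})$, where $\lambda,\mu=(1\pm\sqrt{129})/2$ have product
$-2^5$. If (b) fails, then $[F:\Q]$ is a sum of $4$s and $9$s. Together with
\cite{FK}, this gives the following.

\begin{cor}
Asymptotic FLT holds over
\begin{enumerate}[label=(\roman*)]
\item every totally real field with a prime of norm $2$ whose degree is
$2$, $3$, $5$, $6$, $7$, $10$, $11$, $14$, $15$, $19$ or $23$;
\item $\Q(\sqrt d)$, for every squarefree $d\ge 2$ with $d\ne 5$ and
$d\not\equiv 21\pmod{24}$.
\end{enumerate}
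\end{cor}

Theorem~\ref{thm:main} follows from a result in which the behaviour of $2$
is arbitrary.

\begin{theorem}\label{thm:second}
Let $F$ be a totally real field satisfying (b), and let $p$ be a sufficiently
large prime. Then every solution to \eqref{eqn:Fermat} satisfies
$\ord_\fq(x)=\ord_\fq(y)=\ord_\fq(z)$ for all $\fq\mid 2$.
\end{theorem}

The Legendre family has bad reduction at $2$, so the primes above $2$ stay in
the level of the usual Frey curve. We use instead the compatible system
$\rho_t$ of representations of $G_{F(\omega)}$ attached to
${}_3F_2(\frac13,\frac13,\frac13;1,1;t)$, where $\omega$ is a primitive cube
root of unity and $t=-x^p/z^p$. This family has good reduction at $2$. If
$\fq\mid z$, level lowering produces one of finitely many cusp forms on
$\GL_3$, unramified at $\fq$, whose Satake parameters there violate the
Ramanujan bound modulo $p$. This bounds $p$. Most of the work goes into the
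following theorem, whose terms are defined in Section~\ref{sec:hyp}.

\begin{theorem}\label{thm:aut}
Let $F$ be a totally real field and $t\in F\setminus\{0,1\}$. Suppose
\begin{enumerate}[label=(\roman*)]
\item $\rho_t$ is Steinberg at some finite place;
\item the projective image of $\rho_t$ modulo $2$ contains
$T\cong(\Z/3\Z)^2$.
\end{enumerate}
Then $\rho_t$ is automorphic over $F(\omega)$.
\end{theorem}

The idea of using rigid local systems as Frey objects, and of proving their
modularity through congruences between them, is due to Darmon \cite{Darmon},
who works in rank $2$. We also use a variant of Wiles' $3$--$5$ switch. Our
level lowering depends on the recent preprint \cite{BLL}.

Section~\ref{sec:hyp} describes the hypergeometric sheaves we need.
Section~\ref{sec:lift} establishes an automorphy lifting theorem, from which
Theorem~\ref{thm:aut} is deduced in Section~\ref{sec:aut}. Hypothesis (b)
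enters in Section~\ref{sec:wild}, and Section~\ref{sec:lower} treats level
lowering. Theorems~\ref{thm:main} and~\ref{thm:second} are proved in
Section~\ref{sec:main}. Section~\ref{sec:limits} says what is left open.

\section{Two hypergeometric sheaves}\label{sec:hyp}
Throughout, $K$ is a CM field with maximal totally real subfield $F$ and
complex conjugation $c$. We call
$\rho:G_K\to\GL_3(\overline{\Q}_\ell)$ \textbf{admissible} if it is finitely
ramified, de Rham with Hodge--Tate weights $-1,0,1$ at every embedding, and
$\rho^c\cong\rho^\vee$. We call it \textbf{automorphic} if it comes from a
cuspidal representation of $\GL_3(\mathbb A_K)$. In that case local--global
compatibility and purity hold at all finite places \cite{Caraiani}.
Automorphy is insensitive to twisting by finite order characters with
$\psi^c=\psi^{-1}$, and to solvable totally real base change preserving
irreducibility \cite[Lemma 2.2.2]{BLGGT}. We call $\rho$ \textbf{Steinberg}
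at $v$ if its monodromy operator there satisfies $N^2\neq 0$.

Let $j$ act on $\GL_3$ by inverse transpose. Since $3$ is odd, a conjugate
self-duality of an absolutely irreducible representation is symmetric. It
therefore extends the representation to a homomorphism
$G_F\to\GL_3\rtimes\langle j\rangle$.

Let $\cU=\PP^1\setminus\{0,1,\infty\}$, and let
$\beta_1,\beta_2,\beta_3\ne1$ be $m$-th roots of unity. Let $\mathcal L_i$
be the Kummer sheaf in $1-x$ on $\cU$ with monodromy $\beta_i$ at infinity.
Write $\mathrm{pr}:\cU^3\to\mathbb G_m$ for the product map, and put
\[
\cH(\beta_1,\beta_2,\beta_3)=
R^2\mathrm{pr}_!(\mathcal L_1\boxtimes\mathcal L_2\boxtimes\mathcal L_3)(1).
\]
We use the following properties \cite[\S\S 8.4, 8.17]{Katz}.
\begin{enumerate}[label=(H\arabic*)]
\item These $\ell$-adic sheaves form a compatible system. They are lisse of
rank $3$ on $\cU$ over $\Z[\zeta_m,1/m\ell]$, pure of weight $0$, and
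conjugate self-dual.
\item Of the local monodromies, $g_0$ is regular unipotent, $g_1-1$ has rank
$1$, and $g_\infty$ has eigenvalues $\beta_1,\beta_2,\beta_3$.
\item If $v\nmid m\ell$ and $t$ meets the cusp $i$ with multiplicity $n$ at
$v$, then inertia at $v$ acts tamely on the fibre at $t$, through $g_i^n$.
This follows from (H1) by Abhyankar's lemma.
\end{enumerate}
Suppose $\zeta_m\in K$ and $t\in\cU(F)$. The fibre at $t$ occurs in $H^2(1)$
of a surface, and regularity of $g_0$ forces Hodge numbers $1,1,1$. So the
fibre is admissible. A pure, regular, totally odd polarized compatible system
is potentially automorphic \cite{PT}. Hence the Weil--Deligne representations
of the semisimplified fibre are pure and independent of $\ell$ at all finite
places, including those above $\ell$. In particular the Steinberg property
can be read off from the Frobenius eigenvalues for any one $\ell$. It implies
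irreducibility over every finite extension.

\begin{lemma}\label{lem:nearzero}
The fibre at $t$ is Steinberg at $v$ if $t$ is $v$-adically close enough to
$0$, in terms of the $\beta_i$ and the residue characteristic of $v$.
\end{lemma}
\begin{proof}
Take $\ell$ prime to $v$. By Puiseux's theorem, a substitution $t=\pi^aw^b$
makes the residual sheaf constant over $V[[w]][1/\pi w]$, where $V$ is the
ring of integers of a large enough local field and $\pi$ is a uniformizer.
The monodromy is then pro-$\ell$. By Abhyankar's lemma, the monodromy
operator at a point $w$ is proportional to $(\ord w/\ord\pi)N_0+N_1$, where
$N_0=b\log g_0$ and $N_1$ is fixed. Its square is non-zero for small $w$.
\end{proof}

With $\zeta$ a primitive fifth root of unity, we set
\[
\cH=\cH(\omega,\omega,\omega),\qquad
\cH'=s^*\cH(-\omega^2,\omega^2\zeta,\omega^2\zeta^{-1}),\qquad
s=-4t/(1-t)^2 .
\]
The substitution is that of Whipple's quadratic transformation. We write
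$\rho_t$ and $\rho_t'$ for the fibres. Since $\det\cH$ is geometrically
constant, $\det\rho_t$ is independent of $t$.

\begin{lemma}\label{lem:mono}
\begin{enumerate}[label=(\roman*)]
\item Modulo $2$, the projective geometric monodromy group of $\cH$ is
$\Gamma=T\rtimes\mu_4$, where $T=\Z[i]/3$. The arithmetic one contains $T$ as
a normal subgroup of $2$-power index.
\item Modulo $5$, the projective geometric monodromy group of $\cH$ is
$\PSU_3(5)$, and $\cH'$ is a twist of $\cH$ by a sheaf of rank $1$.
\item Modulo $3$, the sheaf on the $s$-line defining $\cH'$ has projective
geometric monodromy group $\mathrm{SO}_3(9)\cong\PGL_2(9)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case the reductions of $g_0^{-1}$ and $g_\infty$ have no common
eigenvalue. Levelt's argument \cite[\S3]{BH} is valid over any field. It
shows that the reduction is absolutely irreducible, and that these two
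elements are companion matrices in a suitable basis. Thus the reduction is
determined by their characteristic polynomials. It follows that it is special
unitary over $\F_4$ in (i), special unitary over $\F_{25}$ in (ii), and
orthogonal over $\F_9$ in (iii).

(i) The generators have projective orders $4,2,4$. So $\Gamma$ is a quotient
of the triangle group $\Z[i]\rtimes\mu_4$. It lies in $\PSU_3(2)$, of order
$72$, and by irreducibility has no non-trivial normal $2$-subgroup. Hence it
is as stated. Its normalizer lies in $\PGU_3(2)=T\rtimes\SL_2(3)$, and equals
$T\rtimes Q_8$.

(ii) The elements $g_0$ and $g_1$ generate non-conjugate subgroups of order
$5$, so the group has order divisible by $25$. The only maximal subgroups of
$\PSU_3(5)$ with this property are the Borel subgroups \cite{Atlas}, which
are reducible. This gives the first claim. The monodromy of $\cH'$ modulo $5$
is unipotent at $t=0,\infty$, trivial at $t=-1$, and $\omega$ times a
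transvection at $t=1$. A Kummer twist moves the scalar $\omega$ to $\infty$,
and Levelt's argument gives the second claim.

(iii) The group contains elements of orders $3$ and $10$, and no proper
subgroup of $\PGL_2(9)$ does.
\end{proof}

Let $k$ be a sufficiently large finite field of characteristic $\ell$. Put
$\fg=\mathfrak{gl}_3(k)$ for odd $\ell$, and
$\fg=\mathfrak{sl}_3(k)=\mathfrak{pgl}_3(k)$ for $\ell=2$. We call
$H\subset\PGL_3(k)$ \textbf{large} if $H^1(H,\fg)=0$ and $M_3(k)$ is spanned
by the algebras $k[h]$, for $h\in H$ with three distinct eigenvalues.

\begin{lemma}\label{lem:large}
The group $H$ is large in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $\ell=2$ and $T$ is normal in $H$;
\item $\ell=5$ and $\PSU_3(5)\subset H\subset\PGU_3(5)$;
\item $\ell=3$ and $\PSL_2(9)\subset H\subset\PGL_2(9)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The group $T$ is the image of the Heisenberg group of order $27$, whose
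non-central elements have eigenvalues $1,\omega,\omega^2$. Together with $1$
they span $M_3(k)$. Moreover $T$ has odd order and $\fg^T=0$.

In (ii) and (iii) it suffices to treat the smaller group, as its index is
prime to $\ell$.

(ii) The spanning condition holds because $\mathfrak{sl}_3$ is irreducible.
Let $DV$ be a Borel subgroup, with torus
$D=\{\diag(a,a^4,a^{-5}):a\in\F_{25}^\times\}$ and unipotent radical $V$. The
six roots are distinct and non-trivial on $D$, and only the two simple ones
occur in $V^{\mathrm{ab}}\otimes k$. Filtering $\fg$ by weights gives
$\dim Z^1(V,\fg)^D\le2$. The $D$-invariant coboundaries have dimension
$\dim\fg^D-\dim\fg^{DV}=2$. So $H^1(DV,\fg)=0$, which suffices.

(iii) Simple modules for $\SL_2(9)$ in characteristic $3$ have no
self-extensions \cite{AJL}, so $H^1(H,\fg)=0$. For $h$ of order $5$, the
algebra $k[h]$ contains $h-h^{-1}$ and the projection onto the axis of $h$.
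The former elements span the irreducible module of antisymmetric matrices.
The latter span the symmetric matrices, because the $36$ axes in
$\PP^2(\F_9)$ cannot lie on a conic.
\end{proof}

\section{An automorphy lifting theorem}\label{sec:lift}
Let $\OO$ be the ring of integers of a finite extension of $\Q_\ell$, with
uniformizer $\varpi$ and residue field $k$. We take it so large that all
components below are geometrically irreducible. Given a residual
representation, let $R_v$ be the reduced $\OO$-flat quotient of its lifting
ring at $v\nmid\ell$. For $v\mid\ell$ let $R_v$ be the semistable lifting
ring of weights $-1,0,1$. We recall the following from
\cite[\S\S1.2--1.4]{BLGGT}, \cite{Kisin} and \cite[\S1.2]{Allen}.
\begin{itemize}
\item $R_v$ is equidimensional over $\OO$, of relative dimension $9$ if
$v\nmid\ell$ and $9+3[K_v:\Q_\ell]$ if $v\mid\ell$.
\item A point whose Weil--Deligne representation is pure up to twist is
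regular. The rank of $N$ there is the generic rank on its component, since it
is the largest that the Frobenius eigenvalues allow.
\item If the residual representation is trivial, each component is stable
under $\GL_3(\OO)$-conjugation and residually trivial unramified twists.
\end{itemize}
Two admissible representations are \textbf{linked} at $v\mid\ell$ if, over
some finite extension of $K_v$, they are semistable, residually trivial, and
lie on a common component of the semistable lifting ring.

\begin{theorem}\label{thm:lift}
Suppose $\zeta_\ell\in K$. Let $\rho_1,\rho_2$ be admissible $\ell$-adic
representations with the same reduction $\rb$. Suppose
\begin{enumerate}[label=(\roman*)]
\item the projective image $H$ of $G_{K(\mu_{\ell^\infty})}$ under $\rb$ is
large;
\item $\rho_1$ and $\rho_2$ are linked at every $v\mid\ell$;
\item $\det\rho_1=\det\rho_2$ if $\ell=2$.
\end{enumerate}
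If $\rho_1$ is automorphic then so is $\rho_2$.
\end{theorem}

The component at $\ell$ is arbitrary, and there is no condition away from
$\ell$. The treatment of $\zeta_\ell\in K$ follows Thorne \cite{Thorne}. To
change the level we combine Taylor's congruence \cite{Taylor}, expressed
through cycles as in \cite{Shotton}, with a lattice argument in the spirit of
Bella\"iche and Graftieaux \cite{BGr}. The self-duality of patched modules
was exploited by Manning \cite{Manning}. We begin with two local lemmas.

\begin{lemma}\label{lem:linked}
Two admissible representations that are Steinberg at $v\mid\ell$ are linked
at $v$.
\end{lemma}
\begin{proof}
Extend $K_v$ so that both are semistable and residually trivial. By weak
admissibility, after conjugation and an unramified twist both are upper
triangular with diagonal $\epsilon,1,\epsilon^{-1}$, where $\epsilon$ is the
cyclotomic character. All representations of this shape are semistable. Let
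$(a,b,d)$ and $(a',b',d')$ be the entries in positions $12$, $23$, $13$. As
$H^2(K_v,\OO(2))$ is finite, for large $n$ there is a $\varpi\OO$-valued
cochain $d''$ such that
\[
(Xa+\ell^nYa',\ Xb+\ell^nYb',\ X^2d+\ell^{2n}Y^2d'+XYd'')
\]
defines a representation over the domain $\OO\langle X,Y\rangle$. This
family contains the first representation, and the family $(Ya',Yb',Y^2d')$
contains the second. The two families share a Steinberg point, which lies on
just one component.
\end{proof}

Now let $v\nmid\ell$ have norm $q\equiv1\pmod{\ell^2}$, and let $\rb$ be
trivial at $v$. Lifts are pairs $(\Phi,\Sigma)$ with
$\Phi\Sigma\Phi^{-1}=\Sigma^q$. Fix a root of unity $\xi$ of order $\ell^2$.
We write $[Y/\varpi]$ for the cycle of the special fibre of $Y$.

\begin{lemma}\label{lem:Y}
For $i=0,1,2$ there is a unique component $Y_i$ of $R_v$ on which $\Sigma-1$
is nilpotent of generic rank $i$. There is a unique component $Y_*$ on which
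$\Sigma$ has eigenvalues $\xi,1,\xi^{-1}$. Moreover $R_v/\varpi$ has
components $y_0$, $y_2$ such that
\begin{enumerate}[label=(\roman*)]
\item $y_n$ occurs in $[Y_i/\varpi]$ if and only if $i=n$;
\item $y_0$ has multiplicity $1$ in $[Y_0/\varpi]$ and $6$ in $[Y_*/\varpi]$;
\item $y_2$ has multiplicity at most $1$ in $[Y_*/\varpi]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The component $Y_0$ is given by $\Sigma=1$. A point of rank $1$ is integrally
conjugate into the smooth family with $\Sigma=1+dE_{13}$, $\Phi$ upper
triangular and $\Phi_{11}=q\Phi_{33}$. A point of rank $2$ is integrally
conjugate into the family
\begin{gather*}
\Phi=\alpha\begin{pmatrix}q^2&x&z\\0&q&y\\0&0&1\end{pmatrix},\qquad
\Sigma=\begin{pmatrix}1&a&d\\0&1&b\\0&0&1\end{pmatrix},\\
xb-qay+q(q-1)d-\tbinom q2ab=0 .
\end{gather*}
The equation reduces to $xb=ay$, so this family is flat and irreducible. This
gives $Y_1$ and $Y_2$. Points where $\Sigma$ has eigenvalues $\xi,1,\xi^{-1}$
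are regular. They can be made upper triangular, and then degenerate to
diagonal points under conjugation by $\diag(X^2,X,1)$. Up to permutation the
diagonal points form one irreducible family. This gives $Y_*$.

Let $y_0=Y_0/\varpi$. At its generic point $\Phi$ has distinct eigenvalues,
which never happens on $Y_1/\varpi$ or $Y_2/\varpi$. Diagonalize $\Phi$
\'etale locally there. Then $Y_*$ becomes a union of six copies of $Y_0$, one
for each ordering of $\xi,1,\xi^{-1}$.

Let $y_2$ be a component of $Y_2/\varpi$ on which $(\Sigma-1)^2\ne0$; the
displayed family shows that one exists. It lies on neither $Y_0$ nor $Y_1$.
Finally $Y_*/\varpi$ is a closed subscheme of the scheme of commuting pairs
in which $\Sigma$ has characteristic polynomial $(X-1)^3$. That scheme is
smooth of dimension $9$ where $\Sigma$ is regular, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
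\emph{Step 1: reductions.}
If $\ell=2$, twist so that the common determinant has odd order. Let
$K_\infty$ be the extension of $K(\mu_{\ell^\infty})$ with group $H$. Let
$B$ be a power of $\ell$ killing all elements of $\ell$-power order in
$\GL_3(K)$ and $\PGL_3(K)$. It can be chosen in terms of
$\Gal(K(\mu_{\ell^\infty})/K)$ alone. After a solvable base change linearly
disjoint from $K_\infty$, we may suppose that $K/F$ is unramified at all
finite places, and that there is a finite set $S$ of places split in $K$ such
that
\begin{itemize}
\item $S$ contains the places above $\ell$ and those where $\rho_1$ or
$\rho_2$ ramifies, and $\rb$ is trivial at every place of $S$;
\item for $v\mid\ell$, the $\rho_i$ lie on a common component of $R_v$;
\item for the other $v\in S$, inertia acts unipotently and
$q_v\equiv1\pmod{B\ell^2}$.
\end{itemize}
We identify each split place with a place of $K$ above it.

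We deform $G_F\to\widehat G\rtimes\langle j\rangle$, where
$\widehat G=\GL_3$ for odd $\ell$ and $\widehat G=\PGL_3$ for $\ell=2$. Note
that $H^0(F,\fg)=0$. For $\ell=2$ we are fixing the determinant. This removes
one smooth variable from each component considered above, and changes nothing
else. At a real place, lifts correspond to symmetric matrices (up to scalars
if $\ell=2$), so the lifting ring is smooth of relative dimension
$\dim\fg-3$. Put $S'=S\cup\{v\mid\infty\}$. The completed tensor product
$R^{\mathrm{loc}}$ of the local rings at $S'$ then has relative dimension
$\#S'\cdot\dim\fg$.

\emph{Step 2: Taylor--Wiles primes.}
Put $(a,b)=(0,1)$ for odd $\ell$, and $(a,b)=(1,-2)$ for $\ell=2$. Given $n$,
consider split places $v\notin S$ with $q_v\equiv1\pmod{B\ell^n}$ at which
$\rb(\mathrm{Frob}_v)$ has distinct eigenvalues. Choose an eigenprojector
$e_v$, and let $\Delta_v$ be the quotient of $k_v^\times$ of order $\ell^n$.
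We allow lifts on which inertia acts by $(\delta^a,\delta^a,\delta^b)$, where
$\delta$ is a character of $\Delta_v$ and the last entry corresponds to
$e_v$. The dual local condition on $\phi\in H^1(F_v,\fg(1))$ is that $\phi$
be unramified with $\tr(e_v\phi(\mathrm{Frob}_v))=0$.

Let $Q$ be a set of such places, and let $h_Q$ be the dimension of the
subspace of $H^1(G_{F,S},\fg(1))$ cut out by these conditions. By the
Greenberg--Wiles formula, the global deformation ring framed at $S'$ is
generated over $R^{\mathrm{loc}}$ by $\#Q+h_Q-h^0(F,\fg(1))$ elements.

Suppose a cocycle $\phi$ has $\phi(\tau)\neq0$ for some
$\tau\in G_{K_\infty}$. By largeness, some
$\sigma\in G_{K(\mu_{\ell^\infty})}$ has distinct eigenvalues and an
eigenprojector $e$ with $\tr(e\phi(\tau))\ne0$. Then one of
$\tr(e\phi(\sigma))$ and $\tr(e\phi(\tau\sigma))$ is non-zero, and Chebotarev
gives a place that excludes $\phi$. As $H^1(H,\fg)=0$, the classes that
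remain lie in
\[
H^1(\Gal(K_\infty/F),\fg(1))=H^1(\Gal(K(\mu_{\ell^\infty})/F),\fg(1)^H).
\]
For $\ell=2$ this is zero. For odd $\ell$ we have $K=F(\zeta_\ell)$, so the
last Galois group is procyclic and acts trivially on the line $\fg(1)^H$. The
dimension is then $1=h^0(F,\fg(1))$. Put $g=h^1(G_{F,S},\fg(1))$. For each
$n$ we obtain a set $Q$ of size $g$ for which $g$ generators suffice.

\emph{Step 3: patched modules.}
Let $G/F$ be the definite unitary group of $\sum_{i=1}^3 x_ix_i^c$. A
conjugate self-dual cuspidal representation of weight $0$, unramified at the
inert places, has a unique descent to $G$ that is spherical at those places.
This descent has multiplicity one \cite[Chapters 13, 14]{Rog}.

Take a level $U$ which is parahoric at $S$ and hyperspecial elsewhere. Let
$\chi$ be the trivial character of $U$, or else the character
$\eta(u_{11}/u_{33})$ at one Iwahori place $v\nmid\ell$, where $\eta$ has
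order $\ell^2$ and corresponds to $\xi$. At $v\in Q$, shrink $U_v$ to the
kernel of the map
$\left(\begin{smallmatrix}A&*\\ *&d\end{smallmatrix}\right)\mapsto(\det A)^ad^b\in\Delta_v$
on the parahoric of type $(2,1)$. Consider $\OO$-valued forms on $G$ of this
level and character, with the central character given by $\det\rho_1$ if
$\ell=2$. Localize at $\rb$. For $v\in Q$, localize also at the eigenvalue of
the Hecke operator of $\diag(\varpi_v,\varpi_v,1)$ given by the product of
the two Frobenius eigenvalues on $\ker e_v$. Call the result $M_Q$.

The deformation ring acts on $M_Q$ by local--global compatibility. By the
choice of $B$, the isotropy groups of the double cosets (taken modulo the
centre if $\ell=2$) are killed by $\chi$ and map trivially to
$\Delta_Q=\prod\Delta_v$. Hence $M_Q$ is free over $\OO[\Delta_Q]$, and
$M_Q/\varpi$ is independent of $\chi$. A representation contributing to $M_Q$
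is an irreducible principal series at each $v\in Q$, and its Jacquet module
shows that it contributes one line there. Those contributing to the
$\Delta_Q$-coinvariants are exactly those unramified at $Q$.

Taylor--Wiles--Kisin patching, as in \cite[\S4]{Taylor}, now gives
$R_\infty=R^{\mathrm{loc}}[[x_1,\dots,x_g]]$, a power series ring $S_\infty$
of the same dimension with augmentation ideal $\mathfrak a$, and a map
$S_\infty\to R_\infty$. It also gives $R_\infty$-modules $M(U,\chi)$, finite
free over $S_\infty$, with
\begin{gather}
M(U,\chi)/\varpi\cong M(U,1)/\varpi,\label{eqn:modl}\\
(M(U,\chi)/\mathfrak a)[1/\ell]\cong
\bigoplus_\pi\bigotimes_{v\in S}\pi_v^{U_v,\chi}.\label{eqn:fibre}
\end{gather}
Here $\pi$ runs over the automorphic lifts of $\rb$ that are unramified
outside $S$ (with the fixed determinant if $\ell=2$). The isomorphism
\eqref{eqn:fibre} holds for the coinvariants of every $M_Q$, and passes to
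the limit by comparing traces. Both $\rho_i$ are points of
$R_\infty/\mathfrak a$. At an Iwahori place $v\nmid\ell$, the Iwahori--Hecke
algebra acts on $M(U,1)$, and its centre acts through the characteristic
polynomial of $\Phi$.

We also need a duality. Entrywise conjugation $x\mapsto x^c$ on $G$ is
inverse transpose at the split places. Let $w$ have component
$\diag(\varpi_v,\varpi_v,1)^{\pm1}$ at places of type $(2,1)$, and the long
Weyl element at Iwahori places, so that $x\mapsto x^cw$ preserves the level.
For trivial $\chi$, consider the pairing
\[
\langle f,f'\rangle=\sum_x f(x)f'(x^cw)/\#\mathrm{Aut}(x)
\]
on $M_Q$, summed over double cosets. The unramified Hecke operators, the
operators at $Q$, and $\Delta_Q$ are all self-adjoint. The pairing is perfect
up to a power of $\ell$ independent of $Q$. Since
$\Hom_\OO(M_Q,\OO)=\Hom_{\OO[\Delta_Q]}(M_Q,\OO[\Delta_Q])$, it patches to an
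$R_\infty$-linear isomorphism
\begin{equation}\label{eqn:dual}
M(U,1)[1/\ell]\cong\Hom_{S_\infty}(M(U,1),S_\infty)[1/\ell].
\end{equation}
The adjoint on an Iwahori--Hecke algebra is induced by transposition. By the
theorem of Gelfand and Kazhdan, every simple module is self-dual for it.

Each $M(U,\chi)$ is maximal Cohen--Macaulay, so its support is a union of
components of $R_\infty$. Each of these is finite and surjective over
$S_\infty$, so it contains a point $\pi$ from \eqref{eqn:fibre}. Call a
component \emph{automorphic} if it contains such a point. These points are
regular by purity, so $M(U,\chi)$ is free at them. Thus the generic rank of
$M(U,1)$ on an automorphic component is $\prod_v\dim\pi_v^{U_v}$.

On components with unipotent inertia, each factor depends only on the generic
rank of $N$ at $v$. For ranks $0,1,2$ it is $6,3,1$ at Iwahori level. It is
$1$ at hyperspecial, $(2,1)$ and Iwahori level respectively.

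Fix $v\in S$ with $v\nmid\ell$. Write the components with unipotent inertia
as $Z\times Y_i$, where $Z$ accounts for all the other factors of $R_\infty$.
It suffices to show that the automorphy of $Z\times Y_i$ is independent of
$i$. Indeed, we can then pass from the component of $\rho_1$ to one through
$\rho_2$, one place at a time, and apply \eqref{eqn:fibre}.

\emph{Step 4: raising the level.}
Suppose that $Z\times Y_i$ is automorphic and $Z\times Y_{i+1}$ is not. Take
$U_v$ Iwahori, and the other factors of $U$ so that they contribute $1$ to
the rank. Choose a characteristic zero point of $Y_i$ where $\Sigma-1$ has
rank $i$ and $\Phi$ has eigenvalues $\alpha,q\alpha,\beta$. Here $\beta$ is
general if $i=0$, and $\beta=q^2\alpha$ if $i=1$. It lies on no component
other than $Y_i$ and $Y_{i+1}$. Pair it with a general point of $Z$, and let
$(A,\fm)$ be the completed local ring of $Z\times Y_i$ there.

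Over the conjugacy class of $\Sigma$, the possible $\Phi$ form a torsor under
its centralizer. So $A$ is regular, and two eigenvalues of $\Phi$ have a
ratio $x\in A$ with $x-q\in\fm\setminus\fm^2$. By our assumption, the
completion $M$ of $M(U,1)$ at this point is a maximal Cohen--Macaulay
$A$-module. It is therefore free, of rank $6$ if $i=0$ and $3$ if $i=1$. By
\eqref{eqn:dual} it is self-dual over $A$.

The eigenvalues of $\Phi$ are distinct modulo $\fm$. So $M$ is a sum of
weight spaces for the Bernstein subalgebra, indexed by their orderings.
Suppose two orderings differ by an adjacent transposition, which exchanges
eigenvalues with ratio $r$. The corresponding Hecke generator has
off-diagonal parts $f$, $f'$ between the two weight spaces, and the Bernstein
and quadratic relations give
\begin{equation}\label{eqn:ff}
ff'=f'f=(r-q)(qr-1)/(r-1)^2 .
\end{equation}
Adjacent weight spaces thus have equal rank unless $r=q^{\pm1}$ in $A$.
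Counting ranks, every non-zero weight space has rank $1$, and some adjacent
pair of them has $r=x$. Modulo $\fm$, the two weights of such a pair belong
to different simple modules, and $M/\fm M$ has exactly two constituents
\cite[\S2]{Zel}. These are non-isomorphic and self-dual, and $M/\fm M$ is
self-dual, so it is their direct sum. Hence $f,f'\in\fm$ for this pair. Now
\eqref{eqn:ff} gives $x-q\in\fm^2$, a contradiction.

\emph{Step 5: lowering the level.}
Take $U$ Iwahori at all places of $S$, and $\chi$ non-trivial at $v$. Let
$e(Z)>0$ be the sum of the coefficients of $[Z/\varpi]$, and put
\[
r_i=\sum_Z e(Z)\operatorname{rank}_{Z\times Y_i}M(U,1),\qquad
r_*=\sum_Z e(Z)\operatorname{rank}_{Z\times Y_*}M(U,\chi).
\]
The two sides of \eqref{eqn:modl} have the same cycle. Add the coefficients
of the components lying over $y_0$, and then of those lying over $y_2$. By
Lemma~\ref{lem:Y} we obtain $6r_0^{\phantom{*}}/6=r_0=6r_*$ and $r_2\le r_*$.
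Hence $6r_2\le r_0$. By Step 4, each $Z$ that contributes to $r_0$
contributes the same amount to $6r_2$. So no other $Z$ contributes to $r_2$.
Thus automorphy of $Z\times Y_2$ implies that of $Z\times Y_0$. Together with
Step 4, this completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:aut}}\label{sec:aut}
Let $F$ and $t$ be as in the theorem. By (i), $\rho_t$ is irreducible over
every finite extension. It is therefore enough to prove automorphy over a
totally real extension with solvable Galois closure. Hypothesis (ii) survives
Galois extensions of $2$-power degree. So we may suppose that $K=F(\omega)$
contains $\zeta$.

We first move $t$ to a point that is degenerate at $3$ and $5$.

\begin{lemma}\label{lem:switch}
There are a totally real extension $L/F$ with solvable Galois closure, and
$u\in L\setminus\{0,\pm1\}$, such that
\begin{enumerate}[label=(\roman*)]
\item $\rho_t$ and $\rho_u$ give the same homomorphism
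$G_L\to\PGL_3(\F_4)\rtimes\langle j\rangle$, whose image contains $T$;
\item the $2$-adic representations $\rho_t$ and $\rho_u$ are linked at all
places above $2$;
\item $\rho_u$ and $\rho'_u$ are Steinberg at all places above $3$ and $5$;
\item the projective images of $\rho'_u$ modulo $3$ and $5$ contain
$\PSL_2(9)$ and $\PSU_3(5)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Projective monodromy modulo $2$ extends to
$\pi_1(\cU_F)\to\PGL_3(\F_4)\rtimes\langle j\rangle$. Its geometric kernel
and the section given by $t$ generate an open subgroup. Let $X\to\PP^1$ be
the corresponding cover. It is geometrically a connected $\Gamma$-cover, with
an $F$-point $P$ above $t$. If $u$ is the image of a point of $X(L)$, then
the two homomorphisms in (i) agree.

By Lemma~\ref{lem:mono}, $X$ is a curve of genus $1$ on which $T$ acts by
translations. The points above $0$ form a coset of the $3$-torsion. For such
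a point $C$, the class of the divisor $3C$ is therefore rational. It embeds
$X$ as a plane cubic whose flexes are the points above $0$. For each flex
$C$, the involution $R\mapsto2C-R$ belongs to $\Gamma$.

Choose a solvable totally real $F_0/F$, preserving the image modulo $2$, such
that the flexes are rational at all places above $30$. We use Hilbert
irreducibility with weak approximation twice. First choose a line over $F_0$
which meets $X$ in three real points at each real place, and is close to a
flex tangent at each place above $30$. This gives a point $O$ over a totally
real cubic extension $F_1$, close to a flex at every place above $30$. We may
arrange that the image modulo $2$ is again preserved.

Next choose a fibre of the double cover of $\PP^1_{F_1}$ defined by $|2O|$.
We ask that it be real at the real places, close to $\{O,O\}$ above $3$ and
$5$, and close to $\{P,2O-P\}$ above $2$. It gives a point over a totally
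real quadratic extension $L/F_1$. The image $u$ of this point is as close as
we like to $0$ at all places above $15$, and to $t$ at all places above $2$.
This gives (i), and Lemma~\ref{lem:nearzero} gives (iii). The groups in (iv)
are perfect and $\Gamma$ is solvable, so they lie in the geometric monodromy
over $X$. Hilbert irreducibility thus gives (iv).

The completions of $L$ above $2$ have bounded degree. By (H3) and
independence of $\ell$, there is one finite extension of $\Q_2$ over which
all the representations in question are semistable and residually trivial. As
$u$ tends to $t$, the $2$-adic $\rho_u$ tends to $\rho_t$ up to conjugation,
by Krasner's lemma. The semistable ring has finitely many components, and
each is closed. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
We apply Theorem~\ref{thm:lift} with $\ell=3$, $5$ and $2$ in turn. Largeness
comes from Lemmas~\ref{lem:large} and~\ref{lem:switch}. Each time, the two
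reductions will agree as maps to $\PGL_3\rtimes\langle j\rangle$. They
therefore agree on $G_{KL}$ after a twist by a Teichm\"uller character with
$\psi^c=\psi^{-1}$.

Let $\ell=3$, and use an orthonormal basis. The normalizer of
$\mathrm{SO}_3(9)$ in $\PGL_3\rtimes\langle j\rangle$ is
$\PGL_2(9)\times\langle j\rangle$. So $\rho'_u$ gives a homomorphism
$\sigma:G_L\to\PGL_2(9)$. At each real place $s(u)<1$, so $s(u)$ lies in a
real interval ending at the cusp $0$. Complex conjugation therefore inverts a
loop around $0$, which has order $3$ in $\PGL_2(9)$. An involution that
inverts an element of order $3$ is conjugate to $\diag(-1,1)$, and so lies in
$\PSL_2(9)$.

Allen, Khare and Thorne \cite{AKT} prove that an absolutely irreducible
$G_L\to\PGL_2(9)$ is modular if it sends all complex conjugations to
involutions of $\PSL_2(9)$. So $\sigma$ lifts to a modular representation
$\overline r$, irreducible over $L(\omega)$. Make a solvable base change,
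preserving all our images, so that $\overline r$ and the mod $3$ cyclotomic
character are trivial above $3$. By \cite[Th\'eor\`eme 3.2.2]{BD}, such an
$\overline r$ has a modular lift $r$ of parallel weight $2$ with any
prescribed local types that occur for local lifts. We take $r$ Steinberg
above $3$. Then $\ad^0r$ is automorphic by the Gelbart--Jacquet lift. It is
linked to $\rho'_u$ by Lemma~\ref{lem:linked}. Hence $\rho'_u$ is
automorphic.

For $\ell=5$, the projective reductions of $\rho'_u$ and $\rho_u$ agree by
Lemma~\ref{lem:mono}. Their extensions to $G_L$ agree too, since the image
has trivial centralizer. The representations are linked by
Lemma~\ref{lem:linked}, so $\rho_u$ is automorphic.

For $\ell=2$ we compare $\rho_u$ with $\rho_t$, using
Lemma~\ref{lem:switch}. The twisting character has order dividing $3$, so the
determinants remain equal. Hence $\rho_t$ is automorphic.
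\end{proof}

\section{A lemma on wild inertia}\label{sec:wild}
The next lemma supplies both hypothesis (ii) of Theorem~\ref{thm:aut} and
irreducibility modulo $p$.

\begin{lemma}\label{lem:wild}
Let $\fr\mid3$ be a prime of $F$ whose ramification index $e$ is divisible by
neither $4$ nor $9$. Suppose $t$ and $1-t$ are units at $\fr$. Then for at
least one of $\rho_t$ and $\rho_{1-t}$, wild inertia at $\fr$ has projective
image $T$ modulo $2$.
\end{lemma}
\begin{proof}
Let $E$ be the curve $Y^2=X^3-X$, and use $u=X^2$ as a coordinate on
$E/\mu_4$. Multiplication by $3$ induces
\[
\phi(u)=u\,(u^2+6u-3)^4/(3u^2-6u-1)^4 .
\]
The geometric Galois closure of $\phi$ is the $\Gamma$-cover of
Lemma~\ref{lem:mono}. Taking stabilizers identifies $\phi^{-1}(t)$, as a
Galois set, with the nine Sylow $2$-subgroups of $\Gamma$. The group $T$
permutes these simply transitively, and wild inertia maps into $T$. So it
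maps onto $T$ exactly when it is transitive on $\phi^{-1}(t)$.

Let $M$ be the maximal unramified extension of $F_\fr$. There is a point
$R\in E(M)$ above $t$, and $\phi^{-1}(t)\cong[3]^{-1}R$. As $E$ is
supersingular at $3$, the inertia group of $\Q_3$ acts on $E[3]$ through a
tame character onto $\F_9^\times$. The group $G_M$ acts through the $e$-th
powers, hence irreducibly, as $4\nmid e$. Wild inertia translates $[3]^{-1}R$
by a $G_M$-stable subgroup of $E[3]$. So its action is transitive or trivial.

If the lemma fails, there are $u,w$ in a tame extension of $M$ with
$\phi(u)=t$ and $\phi(w)=1-t$. The map $\phi$ reduces to $u^9$, so $u$ and
$w$ are units whose residues have sum $1$. Expanding gives
\[
\phi(u)\equiv u^9+3h(u)\pmod 9,\qquad h(u)=u^7(u+1)(u-1)^3 .
\]
Define $D\in\Z[u,w]$ by $3D=(u+w-1)^9-u^9-w^9+1$. From $\phi(u)+\phi(w)=1$ we
get
\[
(u+w-1)^9\equiv3\bigl(D-h(u)-h(w)\bigr)\pmod 9 .
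\]
In the residue field, put $m=uw$. There $D=m^3$, and
\[
h(u)+h(w)=m^3(u-w)^2(u^2+w^2)=m^3(1-m)(1+m).
\]
So $D-h(u)-h(w)$ reduces to $m^5\neq0$, and $\ord(u+w-1)=\ord(3)/9$. This is
impossible in a tame extension of $M$, as $9\nmid e$.
\end{proof}

\section{Level lowering}\label{sec:lower}
From now on $K=F(\omega)$. Property (H3) controls ramification away from $p$.
At $p$ we need an analogue of the finite flatness of the Frey curve. Let $w$
be one of the parameters $t$, $1-t$, $1/t$. Let $\mathcal F$ be $\cH$,
twisted in the last case by the cubic Kummer sheaf in $w$ that makes the
monodromy at $w=0$ unipotent.

\begin{lemma}\label{lem:FL}
Let $p$ be sufficiently large. Let $w_0$ lie in an unramified extension of
$\Q_p(\omega)$, with valuation $n$ a positive multiple of $p$. Then the fibre
of $\mathcal F$ at $w_0$ is Fontaine--Laffaille modulo $p$, with weights
$-1,0,1$.
\end{lemma}
\begin{proof}
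Generically, $\mathcal F(-1)$ is a direct summand of $H^2$ of a smooth
projective surface over $\Q(\omega)(w)$. One takes an eigenspace for a finite
group, and then the orthogonal complement of the boundary classes. The
surface has a semistable model at $w=0$ after adjoining some $w^{1/m}$. For
large $p$, this model and the projector extend over $W[[w^{1/m}]]$. Here $W$
is an unramified extension of $\Z_p$ containing $\omega$, $\mu_m$ and $w_0$.

By Faltings' logarithmic comparison theorem
\cite[Theorems 2.6$'$, 6.2]{Faltings}, the \'etale cohomology of this family
is associated with the logarithmic Fontaine--Laffaille module given by its de
Rham cohomology. On our summand, the connection is Deligne's canonical
extension. The monodromy is already unipotent on the $w$-line, so $\mu_m$
acts trivially on the fibre at $0$. The module therefore descends to a module
$\mathcal M$ over $W[[w]]$, with Hodge numbers $1,1,1$ at each embedding.

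Rescale $w$ by a unit so that $w_0=p^n$, and use the Frobenius lift
$w\mapsto w^p$. The dual of the mod $p$ fibre of $\mathcal F(-1)$ at $w_0$ is
\[
\Hom_{\mathrm{Fil},\varphi}
\bigl(\mathcal M,\ A_{\mathrm{cris}}/(p,\mathrm{Fil}^p)\bigr),
\qquad w\mapsto[p^\flat]^n .
\]
A Galois element $\sigma$ acts through its action on $A_{\mathrm{cris}}$,
corrected by the operator
$\exp\bigl(n\log(\sigma[p^\flat]/[p^\flat])\nabla_{w\,d/dw}\bigr)$. Since
$p\mid n$, this operator is trivial modulo $p$. Since $n\ge p$, we have
$[p^\flat]^n\in(p,\mathrm{Fil}^p)$. So the representation is the one attached
to the Fontaine--Laffaille module $\mathcal M/(p,w)$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $p\ge11$ be unramified in $K$. Let $S$ be a finite set of primes of $F$,
containing those above $3$ and none above $p$. Let $\rho$ be an automorphic
admissible $p$-adic representation. Suppose
\begin{enumerate}[label=(\roman*)]
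\item $\rb$ is absolutely irreducible over $K(\zeta_p)$;
\item $\rb$ is unramified outside $S$ and $p$;
\item $\rb$ is Fontaine--Laffaille above $p$, with weights $-1,0,1$.
\end{enumerate}
Then $\rb$ comes from a cuspidal representation of weight $0$ which is
unramified outside $S$, and which has the same inertial types as $\rho$ at
$S$, ignoring $N$.
\end{lemma}
\begin{proof}
Choose a solvable CM extension $K'$, linearly disjoint from the field cut out
by $\rb$ and $\zeta_p$. We ask that $K'$ be unramified over its totally real
subfield and split at all relevant places, and that $\rho$ become semistable
above $p$. At $v\mid p$, let $J_v$ be the group of integral matrices that are
invertible and diagonal modulo $v$. Let $\eta$ have order $p$ and conductor
$v^2$. The character $\eta(u_{11}/u_{33})$ of $J_v$ is residually trivial,
and the definite unitary group has no rational element of order $p$. So some
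automorphic lift $\rho'$ of $\rb|_{G_{K'}}$ has local components containing
these characters. Such components are principal series with three distinct
inertial characters \cite{Roche}. Thus $\rho'$ is potentially crystalline.

By \cite[Theorem 1.1]{BLL}, for $p\ge5$ every three-dimensional potentially
crystalline representation with weights $0,1,2$ is potentially
diagonalizable. So $\rb|_{G_{K'}}$ is potentially diagonalizably automorphic.

Next, $\rb$ has a polarized Fontaine--Laffaille lift at each $v\mid p$. At
split places this is \cite[Lemma 2.4.1]{CHT}. At inert places we lift through
square-zero extensions. The obstruction to a polarized lift vanishes, because
$H^2(F_v,\ad\rb)$ injects into $H^2(K_v,\ad\rb)$. The classes of
Fontaine--Laffaille lifts over $K_v$ form an affine space. Conjugate duality
acts on it as an involution, which has a fixed point since $p$ is odd. We
reach that fixed point by modifying a polarized lift by a class in
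$H^1(F_v,\ad\rb)$.

Choose components of the polarized local lifting rings as follows: through
these lifts above $p$, through $\rho$ at $S$, and unramified elsewhere. Those
above $p$ are potentially diagonalizable. The image is adequate, as $p\ge11$.
Bellovin and Gee \cite[Theorem 5.2.1]{BG} show that, given a potentially
diagonalizably automorphic lift over such a $K'$, there is a global lift over
$K$ on the chosen components. They do not require the places to split in $K$.
This lift is automorphic over $K'$ by \cite[Theorem 4.2.1]{BLGGT}, and hence
over $K$. Inertial types are constant on components, so the lemma follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:second}}\label{sec:main}
\subsection*{Proof of Theorem~\ref{thm:second}}
Let $\fr\mid3$ be as in (b). Fix primes not dividing $6$ that represent the
ideal classes of $F$. Let $S$ consist of these and the primes above $3$. We
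scale a solution to \eqref{eqn:Fermat} so that $x,y,z$ generate one of the
chosen representatives. Throughout, $p$ is large in terms of $F$.

We first show that $\fr\nmid xyz$. The mod $p$ representation of
$Y^2=X(X-x^p)(X+y^p)$ comes from one of finitely many Hilbert newforms $f$ of
parallel weight $2$; see \cite[Corollary 2.1, Theorems 6, 7, Lemma 3.3]{FS}
and \cite[\S2.1]{FK}. If $\fr\mid xyz$, then the curve has multiplicative
reduction at $\fr$, while $\fr$ does not divide the level of $f$. So $p$
divides the norm of $a_\fr(f)^2-(\mathrm{N}\fr+1)^2$. This is non-zero, which
bounds $p$.

Suppose the theorem fails at $\fq\mid2$. After a permutation we have
$\fq\mid z$. Put $t=-x^p/z^p$, so that $1-t=-y^p/z^p$. By
Lemma~\ref{lem:wild}, after possibly exchanging $x$ and $y$, wild inertia at
$\fr$ has projective image $T$ in $\rho_t$ modulo $2$. By (H3), $\rho_t$ is
Steinberg above $\fq$. So $\rho_t$ is automorphic by Theorem~\ref{thm:aut}.

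Let $\rho$ be a $p$-adic member of the system, twisted by the cubic Kummer
character of $z^{\pm p}$. The sign is chosen to cancel the scalar $\omega$ in
$g_\infty$. Then $\rho$ is admissible and automorphic. We check the
hypotheses of Lemma~\ref{lem:lower}.
\begin{enumerate}[label=(\roman*)]
\item Wild inertia at $\fr$ acts absolutely irreducibly on the $2$-adic
member, and hence on $\rho$. It acts through a finite $3$-group, so it acts
absolutely irreducibly on $\rb$. It is contained in $G_{K(\zeta_p)}$.
\item Outside $S$, the point $t$ meets the cusps with multiplicities
divisible by $p$. By (H3), inertia away from $S$ and $p$ acts through $p$-th
powers of unipotent matrices. These are trivial modulo $p$.
\item At a place above $p$ not dividing $xyz$, the representation $\rho$ is
crystalline by (H1) and independence of $\ell$. At the others we apply
Lemma~\ref{lem:FL}.
\end{enumerate}
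Thus $\rb$ comes from a cuspidal $\pi$ of weight $0$, unramified outside $S$.
The inertial types of $\pi$ at $S$ become trivial over the field cut out by
the twisted $2$-adic member modulo $4$. That field has bounded degree, so the
conductor of $\pi$ is bounded in terms of $F$. Hence $\pi$ belongs to a
finite set independent of $p$ and of the solution.

Let $v$ be a place of $K$ above $\fq$, of norm $q$. Then $\pi_v$ is
unramified. Let $\alpha_1,\alpha_2,\alpha_3$ be its Satake parameters. As
$\rho$ is Steinberg at $v$, two Frobenius eigenvalues of $\rb$ have ratio
$q$. Therefore a prime above $p$ divides the algebraic number
\[
\prod_{i\ne k}(\alpha_i-q\alpha_k).
\]
This number is non-zero, since $|\alpha_i|=1$. It takes finitely many values,
so $p$ is bounded. \qed

\subsection*{Proof of Theorem~\ref{thm:main}}
Let $\fq$ have residue field $\F_2$, and let $p$ be large. By
Theorem~\ref{thm:second}, a solution to \eqref{eqn:Fermat} can be scaled so
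that $x,y,z$ are units at $\fq$. Reducing modulo $\fq$ gives $1+1+1=0$ in
$\F_2$, which is false. \qed

\section{The remaining hypotheses}\label{sec:limits}
We expect Theorem~\ref{thm:main} to hold without (b), but we have not proved
this. That hypothesis is used only through Lemma~\ref{lem:wild}. The main
difficulty in removing it is to exclude a reduction of $\rho_t$ modulo $p$
that is the sum of a character and an irreducible two-dimensional
representation. Theorem~\ref{thm:main} also does not contain the criteria of
\cite{FKS} in which $2$ is inert.

Some hypothesis in place of (a) is needed for an argument of this kind. The
argument rests on the divisibility by $p$ of the valuations of $t$ and $1-t$.
A solution to the unit equation over $F$ has that property for every $p$.

\end{document}
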